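\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Ccat}{\mathsf{C}^*_1\mathsf{cat}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inr}{in}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{examples}[thm]{Examples}
\newtheorem{construction}[thm]{Construction}
\newtheorem*{conventions*}{Conventions}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Mayer--Vietoris for amalgamated free products]
{The Mayer--Vietoris sequence for arbitrary amalgamated free products of C*-algebras}
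\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Cuntz's conjecture that the $K$-theory of every full amalgamated free
product of $\Cs$-algebras fits into a six-term exact sequence. No conditional
expectations, nuclearity or separability are needed. The result is a case of a
theorem on homotopy coequalizers in the unitary model category of
$\Cs$-categories. We also show that the analogous sequences in $KK$-theory and
$E$-theory can fail, in either variable.
\end{abstract}

\maketitle

\section{Introduction}

When a group is glued from two others along a common subgroup, its homology is
computed by a Mayer--Vietoris sequence. The corresponding construction for two
$\Cs$-algebras $A_1,A_2$ with a common subalgebra $D$ is the full amalgamated
free product $A_1*_DA_2$. In 1982 Cuntz~\cite{Cu} computed its $K$-theory when
both $A_k$ retract onto $D$ by $*$-homomorphisms, and conjectured that a
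six-term exact sequence exists in general.

The conjecture has since been confirmed under various assumptions.
Brown~\cite{Br} studied the $\mathrm{Ext}$ groups of free products, and
Pimsner~\cite{Pi} treated crossed products by groups acting on trees.
Germain~\cite{Ge1,Ge2} proposed to derive the sequence from a $KK$-equivalence
between a mapping cone and the suspension of $A_1*_DA_2$, and did so under
hypotheses of $K$-nuclearity. Thomsen~\cite{Th} obtained sequences in $KK$- and
$E$-theory under hypotheses such as finite dimensionality or nuclearity of~$D$,
or the existence of conditional expectations. After related work of
Hasegawa~\cite{Ha}, Fima and Germain~\cite{FG1,FG2} established the sequences
in $KK$-theory for all amalgams, and all graphs of $\Cs$-algebras, that admit
conditional expectations onto the amalgamated subalgebras. As far as we know,
the general case has remained open. Indeed, an arbitrary inclusion
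$D\subseteq A$ offers no useful completely positive maps $A\to D$ from which
to build Kasparov modules.

In this article we remove all such assumptions (see
Corollary~\ref{cor:amalgam}):

\begin{thm*}
Let $i_k\colon D\to A_k$ $(k=1,2)$ be injective $*$-homomorphisms of
$\Cs$-algebras, and let $j_k\colon A_k\to A_1*_DA_2$ be the canonical maps.
There is a natural exact sequence
\[
\begin{array}{ccccc}
K_0(D)&\xrightarrow{(i_{1*},-i_{2*})}&K_0(A_1)\oplus K_0(A_2)&
\xrightarrow{j_{1*}+j_{2*}}&K_0(A_1*_DA_2)\\[2pt]
\big\uparrow&&&&\big\downarrow\\
K_1(A_1*_DA_2)&\xleftarrow{j_{1*}+j_{2*}}&K_1(A_1)\oplus K_1(A_2)&
\xleftarrow{(i_{1*},-i_{2*})}&K_1(D).
\end{array}
\]
\end{thm*}

Our point of departure is Dell'Ambrogio's homotopy theory of
$\Cs$-categories~\cite{DA}. There, a homotopy between $*$-functors is a
unitary natural transformation, and the cylinder on $D$ is the maximal tensor
product of $D$ with the universal unitary arrow. Accordingly, instead of
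identifying the two copies of $D$, we join them by a universal unitary~$u$.
Amalgams, HNN extensions and fundamental algebras of graphs of $\Cs$-algebras
then become instances of one construction, for which we prove
(Theorem~\ref{thm:six}):

\begin{thm*}
Let $\alpha,\beta\colon D\to A$ be faithful $*$-functors between small
$\Cs$-categories, and let $\iota\colon A\to P$ be their homotopy coequalizer
in the unitary model structure. There is a natural six-term exact sequence
\[
\cdots\to K_n(D)\xrightarrow{\alpha_*-\beta_*}K_n(A)\xrightarrow{\iota_*}
K_n(P)\to K_{n-1}(D)\to\cdots\qquad(n\in\mathbb Z/2).
\]
\end{thm*}

The advantage of this form of the problem is that $u$ is a variable. An
invertible arrow of $P$ can be replaced by one which is linear in $u$, and the
latter is invertible for \emph{every} value of $u$ in every representation
of~$A$. The Hahn--Banach theorem converts this fact into a strict operator
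inequality, solved by a self-adjoint matrix $X$ over $D$. Such an $X$ turns out
to be invertible, and its positive spectral projection is the class in
$K_0(D)$ that we need.

The ingredients have well-known ancestors. Linearization is Higman's trick, as
used by Atiyah and Bott~\cite{AB} for periodicity and by Waldhausen~\cite{Wa}
for free products of rings. Reading off an index from a Lyapunov inequality is
the theme of the inertia theorems of matrix theory~\cite{OS}. The separation
argument is modeled on the ``$S$-procedure'' and the scaling criteria of
robust control~\cite{BFT,MT}.

The earlier results cited above were mostly proved in bivariant $K$-theory.
This cannot be done in general (Theorem~\ref{thm:bivariant}):

\begin{thm*}
There are separable unital $\Cs$-algebras $D\subseteq A$ and $B$ such that none
of the theories $KK_*(B,-)$, $KK_*(-,B)$, $E_*(B,-)$ and $E_*(-,B)$ has a
Mayer--Vietoris sequence for $A*_DA$, whatever the choice of connecting maps.
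\end{thm*}

In particular, the $KK$-equivalence proposed by Germain does not always hold.
The counterexample combines our first theorem with Skandalis's obstruction to
$K$-nuclearity~\cite{Sk}.

\begin{conventions*}
Scalars are complex. All $\Cs$-categories and $*$-functors are unital, and a
unital $\Cs$-algebra is regarded as a $\Cs$-category with one object. A
$*$-functor is \emph{faithful} if it is injective on each Hom space. An
undecorated $\otimes$ is the maximal tensor product. We write $x\gg0$ if the
endomorphism $x$ is positive and invertible.
\end{conventions*}

\section{Recollections on homotopy colimits and $K$-theory}

\subsection{Gluing along a unitary}

Let $\Ccat$ be the category of small $\Cs$-categories. Write $\Cs(A,B)$ for the
$\Cs$-category of $*$-functors $A\to B$ and bounded natural transformations,
and $\mathbf I$ for the universal $\Cs$-category on one unitary arrow $0\to1$.
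We use the following results of~\cite{DA}.
\begin{enumerate}
\item $\Ccat$ has all small colimits. On objects they are colimits of sets, and
their universal property also holds for large targets such as $\Hilb$.
\item The maximal tensor product is a symmetric monoidal structure, and
$\Cs(A\otimes B,C)\simeq\Cs(A,\Cs(B,C))$, where $C$ may be large. In particular
each functor $A\otimes-$ preserves colimits.
\item $\Ccat$ has a model structure whose weak equivalences are the unitary
equivalences. All objects are cofibrant, and
$D\sqcup D\to D\otimes\mathbf I\to D$ is a cylinder on $D$.
\end{enumerate}

\begin{definition}[Homotopy coequalizer]\label{def:P}
The \emph{homotopy coequalizer} of two $*$-functors
$\alpha,\beta\colon D\to A$ is the pushout $P$ of
\[
A\xleftarrow{(\alpha,\beta)}D\sqcup D\longrightarrow D\otimes\mathbf I .
\]
It comes with a $*$-functor $\iota\colon A\to P$, which is the identity on
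objects, and a unitary natural transformation
$u\colon\iota\alpha\to\iota\beta$.
\end{definition}

\begin{lemma}\label{lem:universal}
The $*$-functors $P\to B$ correspond bijectively to pairs $(\pi,w)$, where
$\pi\colon A\to B$ is a $*$-functor and $w\colon\pi\alpha\to\pi\beta$ is a
unitary in $\Cs(D,B)$. The $\Cs$-category $P$ is generated by $\iota(A)$ and the
components of~$u$.
\end{lemma}

\begin{proof}
By (2), a $*$-functor $D\otimes\mathbf I\to B$ is a unitary arrow of
$\Cs(D,B)$. This gives the first claim. It follows that $\id_P$ factors
through the sub-$\Cs$-category generated by $\iota(A)$ and $u$, which gives the
second.
\end{proof}

\begin{examples}\label{ex:P}
(a) Given $A_1\leftarrow D\to A_2$, take $A=A_1\sqcup A_2$. Then $P$ is the
double mapping cylinder, that is, the homotopy pushout of the diagram.

(b) A \emph{graph of $\Cs$-algebras} consists of a connected oriented graph,
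unital $\Cs$-algebras $A_v$ and $D_e$ for its vertices and edges, and unital
injective $*$-homomorphisms $\alpha_e\colon D_e\to A_{s(e)}$ and
$\beta_e\colon D_e\to A_{t(e)}$. These assemble to faithful $*$-functors
\[
\alpha,\beta\colon\coprod_eD_e\longrightarrow\coprod_vA_v .
\]
Choose a maximal tree. The \emph{full fundamental $\Cs$-algebra} $R$ (see
\cite{FG2}) is the universal unital $\Cs$-algebra generated by unital images
of the $A_v$ and unitaries $u_e$, subject to
$u_e\alpha_e(d)=\beta_e(d)u_e$ for all $e$ and $d\in D_e$, and $u_e=1$ for $e$
in the tree. A segment gives an amalgamated free product, and a loop gives an
HNN extension.
\end{examples}

\begin{lemma}\label{lem:graph}
In Example~\ref{ex:P}\,(b), the evident $*$-functor $P\to R$ is a unitary
equivalence.
\end{lemma}

\begin{proof}
Fix a vertex $o$. Let $\tau_v\in P(o,v)$ be the product of the unitaries
$u_e^{\pm1}$ along the path in the tree from $o$ to~$v$. The assignments
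$a\mapsto\tau_v^*\iota(a)\tau_v$ for $a\in A_v$ and
$u_e\mapsto\tau_{t(e)}^*u_e\tau_{s(e)}$ define a $*$-functor $R\to P$. On
generators we see that $R\to P\to R$ is the identity, and that $\tau$ is a
unitary isomorphism from $P\to R\to P$ to $\id_P$.
\end{proof}

\subsection{Some basic facts on $K$-theory}\label{subsec:K}

For a $\Cs$-category $A$, let $A^\natural$ be its completion under finite
direct sums and ranges of projections (see~\cite{DT}). Its objects are the
projection matrices over $A$, and its arrows are the matrices compressed by
these. Every $*$-functor and every unitary natural transformation extends to
the completions, and we keep the same names for the extensions. Faithfulness
is preserved.

A \emph{representation} is a $*$-functor to $\Hilb$. Up to unitary
isomorphism, $A$ and $A^\natural$ have the same representations. Every state
on an endomorphism algebra of a $\Cs$-category is a vector state in some
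representation, by the GNS construction~\cite{GLR}.

We shall use two elementary observations. First, a faithful $*$-functor
reflects invertibility, because $f$ is invertible if and only if $f^*f\gg0$
and $ff^*\gg0$. Second, let $m_t$ be a norm-continuous path of arrows with
$m_t^*m_t\gg0$ for all~$t$. If one $m_t$ is invertible, then so are all of
them, because $1-m_t(m_t^*m_t)^{-1}m_t^*$ is a continuous path of projections.

We define $K_0(A)$ and $K_1(A)$ to be Karoubi's groups $K$ and $K^{-1}$ of the
Banach category $A^\natural$ \cite[Ch.~II]{Ka}. They are the colimits, over
finite sets $S$ of objects, of the usual $K$-groups of the algebras
$\End(\bigoplus_{x\in S}x)$. They are invariant under unitary equivalence and
send coproducts to direct sums. By Bott periodicity, there are natural
isomorphisms
\begin{equation}\label{eq:bott}
\ker\big(\mathrm{ev}_{1*}\colon K_n(C(\T)\otimes A)\to K_n(A)\big)
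\simeq K_{n+1}(A)\qquad(n\in\mathbb Z/2).
\end{equation}

Finally we recall the relative group $K_0(\iota)$ of a $*$-functor
$\iota\colon A\to P$ that is bijective on objects \cite[II.2.13--2.16]{Ka}. A
\emph{triple} $(F,F',x)$ consists of objects $F,F'$ of $A^\natural$ and an
invertible arrow $x\colon\iota F\to\iota F'$ of~$P^\natural$. Two triples are
\emph{isomorphic} if they differ by isomorphisms of $A^\natural$ at both ends.
A triple is \emph{elementary} if $F=F'$ and $x$ is homotopic to the identity
through invertible arrows. Then $K_0(\iota)$ is the set of triples modulo
isomorphism and addition of elementary triples. It is an abelian group under
direct sum. The class $[x]$ of a triple depends only on the homotopy class of
$x$; it satisfies $[yx]=[x]+[y]$, and it vanishes if $x$ is the image of an
isomorphism of $A^\natural$. There is a natural exact sequence
\cite[II.3.22]{Ka}
\begin{equation}\label{eq:five}
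K_1(A)\xrightarrow{\iota_*}K_1(P)\longrightarrow K_0(\iota)\longrightarrow
K_0(A)\xrightarrow{\iota_*}K_0(P),
\end{equation}
whose third map sends the class of $(F,F',x)$ to $[F]-[F']$.

\section{Lyapunov operators}

From here until the end of \S\ref{subsec:sequences} we fix \emph{faithful}
$*$-functors $\alpha,\beta\colon D\to A$, with $P$, $\iota$ and $u$ as in
Definition~\ref{def:P}. Since $u$ is natural, there is a homomorphism
\begin{equation}\label{eq:theta}
\theta\colon K_0(D)\longrightarrow K_0(\iota),\qquad
[E]\longmapsto[(\alpha E,\beta E,u_E)].
\end{equation}
In this section we find preimages under $\theta$ for the arrows that are linear
in~$u$.

\subsection{Enough representations}

The following lemma says that $u$ takes every value that it conceivably could.
It refines the familiar fact that $\Cs$-algebras embed in their amalgamated
free product~\cite{Bl}.

\begin{lemma}\label{lem:extension}
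Let $\pi$ be a representation of $A$ and $E$ an object of $D^\natural$. Let
$v\in\pi(\alpha E)$ and $v'\in\pi(\beta E)$ satisfy
\[
\langle\pi(\alpha X)v,v\rangle=\langle\pi(\beta X)v',v'\rangle
\qquad\text{for all }X\in\End(E).
\]
Then there are representations $\omega$ of $A$ and $\Pi$ of $P$ such that
$\Pi\iota=\pi\oplus\omega$ and $\Pi(u_E)v=v'$.
\end{lemma}

\begin{proof}
For every arrow $d$ of $D^\natural$ with source $E$, the vectors
$\pi(\alpha d)v$ and $\pi(\beta d)v'$ have the same norm. Hence
$\pi(\alpha d)v\mapsto\pi(\beta d)v'$ defines a unitary isomorphism
$w_0\colon\sigma\to\sigma'$ between the subrepresentations
$\sigma\subseteq\pi\alpha$ and $\sigma'\subseteq\pi\beta$ generated by $v$
and~$v'$.

By the dimension of a representation we mean the sum of the dimensions of its
Hilbert spaces. Choose an infinite cardinal $\kappa$ which bounds $\dim\pi$,
the number of arrows of $A$ and of $D$, and the number of states on
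endomorphism algebras of~$A$. Let $\omega$ be the sum of $\kappa$ copies of the
GNS representation of each of these states. Then $(\pi\oplus\omega)\alpha$ and
$(\pi\oplus\omega)\beta$ have dimension at most $\kappa$.

We claim that every representation of $D$ of dimension at most $\kappa$ embeds
in $\omega\alpha$. Such a representation is a sum of at most $\kappa$ cyclic
ones, each of which is the GNS representation of a state on some $D(x,x)$.
Since $\alpha$ is faithful, that state extends to a state $\psi$ on
$A(\alpha x,\alpha x)$. The cyclic representation then embeds in
$\pi_\psi\alpha$, where $\pi_\psi$ is the GNS representation of $\psi$. Using
different summands of $\omega$ for different cyclic pieces proves the claim.
The same holds for $\omega\beta$.

Consequently the complements $(\pi\oplus\omega)\alpha\ominus\sigma$ and
$(\pi\oplus\omega)\beta\ominus\sigma'$ embed in each other. They are therefore
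unitarily isomorphic, by the Schr\"oder--Bernstein theorem for projections in
the von Neumann algebra of endomorphisms of their sum. Thus $w_0$ extends to a
unitary $w\colon(\pi\oplus\omega)\alpha\to(\pi\oplus\omega)\beta$. Let $\Pi$
correspond to $(\pi\oplus\omega,w)$ under Lemma~\ref{lem:universal}.
\end{proof}

Taking $\pi$ faithful and $v=v'=0$, we see that $\iota$ is faithful. From now on
we regard $A^\natural$ as a subcategory of $P^\natural$.

\subsection{Pencils and their inertia}

\begin{definition}[Pencil]
A \emph{pencil} consists of objects $F,F'$ of $A^\natural$, an object $E$ of
$D^\natural$, and an arrow
\[
r=(c,\ a,\ b)\colon F\oplus\alpha E\oplus\beta E\longrightarrow F'
\]
of $A^\natural$. Its \emph{value} is the arrow
\[
m=rj=(c,\ a+bu_E)\colon F\oplus\alpha E\longrightarrow F',\qquad
\text{where } j=1_F\oplus\binom{1}{u_E},
\]
of $P^\natural$. The pencil is \emph{regular} if $m$ is invertible.
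\end{definition}

\begin{definition}[Lyapunov operator]
For self-adjoint $X\in\End(E)$, put
\[
Q_X=0\oplus\alpha X\oplus(-\beta X)\in
\End(F\oplus\alpha E\oplus\beta E).
\]
We call $X$ a \emph{Lyapunov operator} for the pencil $r$ if
$r^*r+Q_X\gg0$.
\end{definition}

This condition is an inequality in $A^\natural$ and makes no mention of $P$.
It is tied to $P$ by the identity
\begin{equation}\label{eq:isotropic}
j^*Q_Xj=0,
\end{equation}
which expresses the naturality of~$u$.

\begin{prop}\label{prop:lyapunov}
A regular pencil has a Lyapunov operator, and all its Lyapunov operators are
invertible.
\end{prop}

\begin{proof}
Let $B$ be the endomorphism algebra of $F\oplus\alpha E\oplus\beta E$ in
$A^\natural$; we may assume $B\neq0$. Suppose that there is no Lyapunov
operator. Then the real affine subspace $\{r^*r+Q_X\mid X=X^*\}$ of the
self-adjoint part of $B$ misses the open convex cone $\{x\gg0\}$. By the
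Hahn--Banach theorem, there is a state $\varphi$ on $B$ with
$\varphi(r^*r+Q_X)\le0$ for all self-adjoint $X$. As $X$ ranges over a real
vector space, this forces
\[
\varphi(Q_X)=0\ \text{ for all }X=X^*,\qquad\varphi(r^*r)=0 .
\]
Write $\varphi$ as the state of a unit vector $z=(\xi,v,v')$ in a
representation $\pi$ of~$A$. The second equation says that $\pi(r)z=0$. The
first says that $v$ and $v'$ satisfy the hypothesis of
Lemma~\ref{lem:extension}. In the resulting representation $\Pi$ of $P$ we have
$z=\Pi(j)(\xi,v)$, and hence $\Pi(m)(\xi,v)=0$. Since $m$ is invertible,
$(\xi,v)=0$ and so $z=0$, a contradiction.

Now suppose that a Lyapunov operator $X$ is not invertible. Since
$\iota\alpha$ is faithful, $\alpha X$ is not invertible in $P^\natural$, so some
state of the algebra $P^\natural(\alpha E,\alpha E)$ annihilates
$(\alpha X)^2$. In its GNS representation, which we omit from the notation,
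there is a unit vector $v$ with $(\alpha X)v=0$. Put
\[
y=(0,v,0),\qquad\eta=m^{-1}ry,\qquad z=y-j\eta .
\]
Then $rz=0$. Moreover $Q_Xy=0$, so
$\langle Q_Xz,z\rangle=\langle j^*Q_Xj\eta,\eta\rangle=0$ by
\eqref{eq:isotropic}. As $r^*r+Q_X\gg0$, we get $z=0$. Thus $(0,v,0)$ lies in
the range of $j$, which means $u_Ev=0$. This is impossible, $u_E$ being
unitary.
\end{proof}

\begin{definition}[Inertia]
The \emph{inertia} of a regular pencil $r$ is
\[
\inr(r)=[\chi_{(0,\infty)}(X)]\in K_0(D),
\]
where $X$ is any Lyapunov operator for~$r$.
\end{definition}

The Lyapunov operators of $r$ form a convex set, which by
Proposition~\ref{prop:lyapunov} is nonempty and consists of invertible
elements. Their positive spectral projections therefore belong to $\End(E)$
and are mutually homotopic. So the inertia is well defined.

\begin{lemma}\label{lem:inertia}
The inertia has the following properties.
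\begin{enumerate}
\item[(i)] It is constant along norm-continuous paths $r_t$ of regular pencils
with fixed $F,F',E$.
\item[(ii)] It is additive under direct sums, and is unchanged if $E$ is
replaced by a unitarily isomorphic object.
\item[(iii)] If $f\colon F_1\to F$ and $g\colon F'\to F_1'$ are isomorphisms of
$A^\natural$, then $r'=gr(f\oplus1\oplus1)$ has the same inertia as $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Lyapunov operator for $r$ also serves for all nearby pencils, which gives
(i). For (ii), take direct sums and unitary conjugates of Lyapunov operators.
For (iii), let $X$ be a Lyapunov operator for $r$ and choose $\delta>0$ with
$g^*g\geq\delta$. Then
\[
r'^*r'+Q_{\delta X}\geq
\delta\,(f\oplus1\oplus1)^*(r^*r+Q_X)(f\oplus1\oplus1)\gg0 ,
\]
so $\delta X$ is a Lyapunov operator for $r'$.
\end{proof}

\begin{prop}\label{prop:deform}
If $r$ is a regular pencil with value $m$, then $[m]=\theta(\inr(r))$ in
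$K_0(\iota)$.
\end{prop}

\begin{proof}
Choose a Lyapunov operator $X$. Let $e_\pm$ be its positive and negative
spectral projections, and $E\simeq E_+\oplus E_-$ the corresponding
decomposition. For $0\le t\le1$ put
\[
j_t=1_F\oplus\binom{\alpha(te_++e_-)}{u_E\,\alpha(e_++te_-)},
\qquad m_t=rj_t .
\]
Using the naturality of $u$, we compute
\[
j_t^*j_t=1\oplus(1+t^2)\geq1,\qquad
j_t^*Q_Xj_t=0\oplus(t^2-1)\,\alpha(|X|)\le0 .
\]
Therefore $m_t^*m_t\geq j_t^*(r^*r+Q_X)j_t\gg0$ for every $t$. Since $m_1=m$ is
invertible, all $m_t$ are invertible (\S\ref{subsec:K}), and $[m]=[m_0]$.
Now
\[
m_0=n\circ(1_F\oplus u_{E_+}\oplus1_{\alpha E_-}),\qquad
n=(c,\ b|_{\beta E_+},\ a|_{\alpha E_-}).
\]
The arrow $n$ lies in $A^\natural$. It is invertible in $P^\natural$, hence in
$A^\natural$, so $[n]=0$. We conclude that $[m]=[u_{E_+}]=\theta[E_+]$.
\end{proof}

\section{The Mayer--Vietoris sequence}

All the results announced in the introduction follow from the next one.

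\begin{thm}\label{thm:main}
The homomorphism $\theta\colon K_0(D)\to K_0(\iota)$ of \eqref{eq:theta} is an
isomorphism.
\end{thm}

We construct its inverse by extending the inertia from pencils to all triples.

\subsection{Linearization}

To keep the formulas short we display pencils through their values. An entry
of the form $a+bu_E$ is always understood to come with a choice of its
coefficients $a$ and $b$, and we write $\inr(m)$ for the inertia of the pencil
so specified.

\begin{definition}[Realization]
Let $F,F'$ be objects of $A^\natural$ and $x\colon F\to F'$ an arrow of
$P^\natural$. A \emph{realization} of $x$ is a pencil with value
\[
m=\begin{pmatrix}c&\ell\\c'&k\end{pmatrix}\colon
F\oplus\alpha E\longrightarrow F'\oplus G
\]
such that $k$ is invertible and $x=c-\ell k^{-1}c'$. Thus $G$, $c$ and $c'$
belong to $A^\natural$, while $\ell$ and $k$ have the form $a+bu_E$.
\end{definition}

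Note that $k$ is itself the value of a regular pencil, whose first object is
zero. The factorization
\[
m=\begin{pmatrix}1&\ell k^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}x&0\\0&k\end{pmatrix}
\begin{pmatrix}1&0\\k^{-1}c'&1\end{pmatrix}
\]
shows that $m$ is invertible if and only if $x$ is. The outer factors are
homotopic to identities, so in that case
\begin{equation}\label{eq:schur}
[x]=[m]-[k]\quad\text{in }K_0(\iota).
\end{equation}

\begin{lemma}\label{lem:dense}
The arrows admitting a realization are dense in $P^\natural(F,F')$.
\end{lemma}

\begin{proof}
An arrow of $A^\natural$ is realized with $E=0$ and $G=0$. The arrows $u_E$ and
$u_E^*$ are realized, respectively, by
\begin{equation}\label{eq:u}
\begin{pmatrix}0&u_E\\-1&1\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}0&1\\-1&u_E\end{pmatrix}.
\end{equation}
Let $x_i=c_i-\ell_ik_i^{-1}c_i'$ be realized using the objects $E_i$
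$(i=0,1)$. If $x_0$ and $x_1$ are parallel and $s_0,s_1$ are scalars, then
$s_0^2x_0+s_1^2x_1$ is realized, using $E_0\oplus E_1$, by
\begin{equation}\label{eq:sum}
\left(\begin{array}{c|cc}
s_0^2c_0+s_1^2c_1&s_0\ell_0&s_1\ell_1\\ \hline
s_0c_0'&k_0&0\\
s_1c_1'&0&k_1
\end{array}\right).
\end{equation}
If they are composable, then $x_1x_0$ is realized by
\[
\left(\begin{array}{c|cc}
c_1c_0&c_1\ell_0&\ell_1\\ \hline
c_0'&k_0&0\\
c_1'c_0&c_1'\ell_0&k_1
\end{array}\right).
\]
Indeed, the inverse of the lower right block sends the lower left column to
the column with entries $k_0^{-1}c_0'$ and $k_1^{-1}c_1'x_0$. So the realized
arrow is $c_1x_0-\ell_1k_1^{-1}c_1'x_0=x_1x_0$.

Thus every sum of products of arrows of $A^\natural$ and of components of $u$
and $u^*$ has a realization. These sums are dense by
Lemma~\ref{lem:universal}, applied to each matrix entry.
\end{proof}

\begin{lemma}\label{lem:segment}
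Let $m_0,m_1$ be realizations of $x_0,x_1\colon F\to F'$, with lower right
blocks $k_0,k_1$. If $(1-t)x_0+tx_1$ is invertible for all $t\in[0,1]$, then
\[
\inr(m_0)-\inr(k_0)=\inr(m_1)-\inr(k_1).
\]
\end{lemma}

\begin{proof}
Put $s_0=\sqrt{1-t}$ and $s_1=\sqrt t$ in \eqref{eq:sum}. This gives a
continuous path of regular pencils. Up to the order of the summands, it starts
at $m_0\oplus k_1$ and ends at $m_1\oplus k_0$. Now apply
Lemma~\ref{lem:inertia}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For an invertible arrow $x$ with a realization $m$ as above, set
\[
\ind(x)=\inr(m)-\inr(k)\in K_0(D).
\]
By Lemma~\ref{lem:segment} with $x_0=x_1$, this does not depend on the
realization. By the same lemma, it takes a single value on the realizable
arrows in any open ball consisting of invertible arrows. Hence, by
Lemma~\ref{lem:dense}, it extends uniquely to a locally constant function on
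all invertible arrows $F\to F'$.

This function on triples is homotopy invariant. It is additive by
Lemma~\ref{lem:inertia}\,(ii) and invariant under isomorphism by
Lemma~\ref{lem:inertia}\,(iii); in both cases it suffices, by density, to
consider realizable arrows. It vanishes on identities, which are realized with
$E=0$. So it defines a homomorphism $\ind\colon K_0(\iota)\to K_0(D)$.

Every class in $K_0(\iota)$ is represented by a realizable $x$, for which
\eqref{eq:schur} and Proposition~\ref{prop:deform} give
\[
\theta(\ind(x))=[m]-[k]=[x].
\]
It remains to see that $\ind(u_E)=[E]$. For the first pencil in \eqref{eq:u} we
have
\[
r=\begin{pmatrix}0&0&1\\-1&1&0\end{pmatrix},\qquad
r^*r+Q_{1/2}=\begin{pmatrix}1&-1&0\\-1&3/2&0\\0&0&1/2\end{pmatrix}\gg0,
\]
so its inertia is $[E]$. Its lower right block is the pencil
$(1,\ 0)\colon\alpha E\oplus\beta E\to\alpha E$. This has the Lyapunov operator
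$-1/2$, so its inertia is zero. Thus $\ind(u_E)=[E]$, as required.
\end{proof}

\subsection{The exact sequences}\label{subsec:sequences}

\begin{thm}\label{thm:six}
For faithful $*$-functors $\alpha,\beta\colon D\to A$ with homotopy coequalizer
$\iota\colon A\to P$, there is an exact sequence, natural in the diagram
$(\alpha,\beta)$:
\[
\begin{array}{ccccc}
K_0(D)&\xrightarrow{\alpha_*-\beta_*}&K_0(A)&\xrightarrow{\ \iota_*\ }&K_0(P)\\[2pt]
\big\uparrow&&&&\big\downarrow\\
K_1(P)&\xleftarrow{\ \iota_*\ }&K_1(A)&\xleftarrow{\alpha_*-\beta_*}&K_1(D).
\end{array}
\]
\end{thm}

\begin{proof}
The map $\theta$ is natural. So Theorem~\ref{thm:main} turns \eqref{eq:five}
into a natural exact sequence
\begin{equation}\label{eq:half}
K_1(A)\to K_1(P)\to K_0(D)\xrightarrow{\alpha_*-\beta_*}K_0(A)\to K_0(P).
\end{equation}
Now tensor the diagram with $C(\T)$. Since $C(\T)$ is nuclear, this replaces
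each Hom space by the space of continuous functions from $\T$ into it. Hence
$\id\otimes\alpha$ and $\id\otimes\beta$ are faithful. Their homotopy
coequalizer is $C(\T)\otimes P$, because $C(\T)\otimes-$ preserves colimits.

The original diagram is a retract of the new one, by means of constant
functions and evaluation at~$1$. So the sequence \eqref{eq:half} of the new
diagram is the direct sum of the original one and of the kernel of evaluation.
This kernel is therefore exact, and by \eqref{eq:bott} it reads
\[
K_0(A)\to K_0(P)\to K_1(D)\xrightarrow{\alpha_*-\beta_*}K_1(A)\to K_1(P).
\]
The two sequences together give exactness at all six places.
\end{proof}

\begin{cor}\label{cor:graph}
For every graph of $\Cs$-algebras, with full fundamental $\Cs$-algebra $R$,
there is a six-term exact sequence
\[
\cdots\to\bigoplus_eK_n(D_e)\xrightarrow{\sum_e(\alpha_{e*}-\beta_{e*})}
\bigoplus_vK_n(A_v)\to K_n(R)\to\bigoplus_eK_{n-1}(D_e)\to\cdots
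\]
\end{cor}

\begin{proof}
Combine Theorem~\ref{thm:six} with Lemma~\ref{lem:graph}.
\end{proof}

\begin{cor}[Cuntz's conjecture]\label{cor:amalgam}
For injective $*$-homomorphisms $i_k\colon D\to A_k$ $(k=1,2)$ of arbitrary
$\Cs$-algebras, there is a natural six-term exact sequence
\[
K_n(D)\xrightarrow{(i_{1*},-i_{2*})}K_n(A_1)\oplus K_n(A_2)
\xrightarrow{j_{1*}+j_{2*}}K_n(A_1*_DA_2)\to K_{n-1}(D).
\]
\end{cor}

\begin{proof}
If the algebras and the maps are unital, this is Corollary~\ref{cor:graph} for
a segment. In general, adjoin new units to all three algebras. Unitalization
is a left adjoint, so $(A_1*_DA_2)^+=A_1^+*_{D^+}A_2^+$. The diagram
$\C\leftarrow\C\to\C$ is a retract of $A_1^+\leftarrow D^+\to A_2^+$. By
naturality its sequence splits off, and the complementary summand is the
sequence we want.
\end{proof}

\begin{remark}
Injectivity cannot be omitted. Let $D=C(\T)$ and $A_1=A_2=\C$, with both maps
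given by evaluation at~$1$. The pushout is $\C$, and an exact sequence as above
would force $K_1(C(\T))=0$.
\end{remark}

\subsection{Trouble in the bivariant world}

For a unital inclusion $i\colon D\to A$ and a unital $\Cs$-algebra $C$, the map
$C\otimes D\to C\otimes A$ need not be injective. Denote its image by $D_C$.
Since $C\otimes-$ preserves pushouts, we have
\begin{equation}\label{eq:coefficients}
C\otimes(A*_DA)=(C\otimes A)*_{C\otimes D}(C\otimes A)
=(C\otimes A)*_{D_C}(C\otimes A).
\end{equation}
So the Mayer--Vietoris sequence of this algebra involves $D_C$, whereas a
bivariant theorem would predict $C\otimes D$.

\begin{example}
Let $D$ be any unital subalgebra of the Cuntz algebra $A=\mathcal O_2$. As
$\mathcal O_2$ is nuclear, $D_C=C\otimes_{\min}D$. As
$K_*(C\otimes\mathcal O_2)=0$, Corollary~\ref{cor:amalgam} yields
\[
K_{n+1}\big(C\otimes_{\max}(\mathcal O_2*_D\mathcal O_2)\big)\simeq
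K_n(C\otimes_{\min}D).
\]
\end{example}

To exploit this discrepancy, we use an amalgam for which the connecting maps
play no role. Let $h$ be a $\mathbb Z/2$-graded homotopy invariant functor from
separable $\Cs$-algebras to abelian groups. We say that $h$ \emph{has a
Mayer--Vietoris sequence} for $A*_DA$ if there exist connecting maps making the
sequence of Corollary~\ref{cor:amalgam} exact with $h$ in place of~$K$. For
contravariant $h$, the arrows are reversed.

\begin{lemma}\label{lem:epi}
Let $i\colon D\to A$ be an inclusion of separable $\Cs$-algebras such that
$j_1\colon A\to A*_DA$ is a homotopy equivalence, in the usual point-norm
sense. If $h$ has a Mayer--Vietoris sequence for $A*_DA$, then $h(i)$ is an
isomorphism. In particular $K_*(i)$ is an isomorphism.
\end{lemma}

\begin{proof}
The fold map $A*_DA\to A$ is left inverse to both $j_1$ and $j_2$, so
$h(j_1)=h(j_2)$ is an isomorphism. In the covariant case, $h(j_1)+h(j_2)$ is
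therefore surjective, and its kernel is the antidiagonal copy of $h(A)$. By
exactness the connecting maps vanish, and $h(D)$ maps isomorphically onto that
kernel. The contravariant case is dual. The last claim follows from
Corollary~\ref{cor:amalgam}.
\end{proof}

\begin{construction}\label{con:example}
Let $\Gamma$ be a cocompact lattice in $\mathrm{Sp}(2,1)$. It is an infinite
hyperbolic group with Kazhdan's property~(T). Let $D=\Cs_r(\Gamma)$, with
canonical unitaries $\lambda_g$. Since $\Gamma$ is not amenable, it has a
paradoxical decomposition. Thus there are a partition
$\Gamma=S_1\sqcup\dots\sqcup S_N$ and elements $g_1,\dots,g_N$ such that the
sets $g_\nu S_\nu$ cover each point of $\Gamma$ exactly twice.

Let $A$ be the universal unital $\Cs$-algebra generated by a unital image of $D$
and elements $x_1,\dots,x_N$ subject to
\begin{equation}\label{eq:paradox}
x_\nu\geq0,\qquad\sum_\nu x_\nu=1,\qquad
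\sum_\nu\lambda_{g_\nu}x_\nu\lambda_{g_\nu}^*=2 .
\end{equation}
The relations force $\|x_\nu\|\le1$, so $A$ exists, and it is separable. The
characteristic functions of the sets $S_\nu$ satisfy \eqref{eq:paradox} on
$\ell^2\Gamma$. Hence the canonical map $i\colon D\to A$ is injective.
\end{construction}

We need two classical facts about $\Gamma$, both used by Skandalis in~\cite{Sk}.
\begin{enumerate}
\item[(a)] The full group algebra $\Cs(\Gamma)$ contains a projection which
acts, in every unitary representation, as the projection onto the invariant
vectors~\cite{AW}.
\item[(b)] Let $\mu\colon D\otimes D\to\mathcal L(\ell^2\Gamma)$ be the product
of the left and right regular representations. Then $\mu$ maps the kernel of
$D\otimes D\to D\otimes_{\min}D$ into the compact operators
(\cite[\S4]{Sk}; see also \cite[\S5.3]{BO}).
\end{enumerate}

\begin{prop}\label{prop:example}
In Construction~\ref{con:example}, the map $j_1\colon A\to A*_DA$ is a homotopy
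equivalence, but $i\colon D\to A$ is not invertible in $E$-theory.
\end{prop}

\begin{proof}
The solutions of \eqref{eq:paradox} form a convex set. So for $t\in[0,1]$ there
is an endomorphism of $A*_DA$ which fixes $j_1(A)$ pointwise and sends
$j_2(x_\nu)$ to $(1-t)j_2(x_\nu)+tj_1(x_\nu)$. These endomorphisms form a
homotopy from the identity to the composite of the fold map with $j_1$. This
proves the first claim.

Take $C=D$ in \eqref{eq:coefficients}. The map $\id\otimes j_1$ is again a
homotopy equivalence. By Lemma~\ref{lem:epi}, the inclusion
$D_C\to D\otimes A$ therefore induces an isomorphism in $K$-theory.

Let $J$ be the kernel of the surjection $D\otimes D\to D_C$. Let
$q\in D\otimes D$ be the image of the projection in (a) under
$g\mapsto\lambda_g\otimes\lambda_g$. We claim that $q\in J$. Otherwise, some
representation of $D\otimes A$ has a unit vector $\xi$ fixed by all
$\lambda_g\otimes\lambda_g$. The state
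$a\mapsto\langle(1\otimes a)\xi,\xi\rangle$ on $A$ is then invariant under
conjugation by the $\lambda_g$. Applying it to \eqref{eq:paradox} gives $1=2$.
This proves the claim.

Since $D\otimes_{\min}D\to D\otimes_{\min}A$ is injective, $J$ lies in the
kernel of $D\otimes D\to D\otimes_{\min}D$. By (b), $\mu$ maps $J$ into the
compact operators. The projection $\mu(q)$ is not zero, because it fixes the
basis vector at the identity of $\Gamma$. Hence $[q]\neq0$ in $K_0(J)$. By the
six-term sequence of an extension, $K_*(D\otimes D)\to K_*(D_C)$ is not an
isomorphism. Consequently neither is
\[
(\id\otimes i)_*\colon K_*(D\otimes D)\longrightarrow K_*(D\otimes A).
\]
But the functor $K_*(D\otimes-)$ on separable $\Cs$-algebras is homotopy
invariant, stable and half-exact, since the maximal tensor product is exact.
Every such functor factors through $E$-theory~\cite{Hi}. So $i$ is not
invertible there.
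\end{proof}

\begin{thm}\label{thm:bivariant}
Let $D\subseteq A$ be as in Construction~\ref{con:example}, and let
$B=A\oplus D$. None of $KK_*(B,-)$, $KK_*(-,B)$, $E_*(B,-)$ and $E_*(-,B)$ has
a Mayer--Vietoris sequence for $A*_DA$.
\end{thm}

\begin{proof}
Suppose that $E_*(B,-)$ has one. By Lemma~\ref{lem:epi}, composition with $i$
gives bijections $E(A,D)\to E(A,A)$ and $E(D,D)\to E(D,A)$. The first provides
an element $y$ with $iy=1_A$. Then $i(yi)=i$, so the second gives $yi=1_D$.
This contradicts Proposition~\ref{prop:example}. The argument for $E_*(-,B)$
is dual. In the two remaining cases the same reasoning makes $i$ invertible in
$KK$-theory, and hence in $E$-theory, which is again a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} C.~A. Akemann and M.~E. Walter, \emph{Unbounded negative definite
functions}, Canad. J. Math. \textbf{33} (1981).

\bibitem{AB} M.~Atiyah and R.~Bott, \emph{On the periodicity theorem for
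complex vector bundles}, Acta Math. \textbf{112} (1964).

\bibitem{BFT} H.~Bercovici, C.~Foias and A.~Tannenbaum, \emph{Structured
interpolation theory}, Oper. Theory Adv. Appl. \textbf{47} (1990).

\bibitem{Bl} B.~Blackadar, \emph{Weak expectations and nuclear $\Cs$-algebras},
Indiana Univ. Math. J. \textbf{27} (1978).

\bibitem{Br} L.~G. Brown, \emph{Ext of certain free product $\Cs$-algebras},
J. Operator Theory \textbf{6} (1981).

\bibitem{BO} N.~P. Brown and N.~Ozawa, \emph{$\Cs$-algebras and
finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc.,
2008.

\bibitem{Cu} J.~Cuntz, \emph{The $K$-groups for free products of
$\Cs$-algebras}, Proc. Sympos. Pure Math. \textbf{38}, Part~1 (1982).

\bibitem{DA} I.~Dell'Ambrogio, \emph{The unitary symmetric monoidal model
category of small $\Cs$-categories}, Homology Homotopy Appl. \textbf{14}
(2012), no.~2.

\bibitem{DT} I.~Dell'Ambrogio and G.~Tabuada, \emph{Morita homotopy theory of
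$\Cs$-categories}, J. Algebra \textbf{398} (2014).

\bibitem{FG1} P.~Fima and E.~Germain, \emph{The $KK$-theory of amalgamated free
products}, Adv. Math. \textbf{369} (2020).

\bibitem{FG2} P.~Fima and E.~Germain, \emph{The $KK$-theory of fundamental
$\Cs$-algebras}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem{Ge1} E.~Germain, \emph{$KK$-theory of the full free product of unital
$\Cs$-algebras}, J. Reine Angew. Math. \textbf{485} (1997).

\bibitem{Ge2} E.~Germain, \emph{Amalgamated free product $\Cs$-algebras and
$KK$-theory}, Fields Inst. Commun. \textbf{12} (1997).

\bibitem{GLR} P.~Ghez, R.~Lima and J.~E. Roberts, \emph{$W^*$-categories},
Pacific J. Math. \textbf{120} (1985).

\bibitem{Ha} K.~Hasegawa, \emph{$KK$-equivalence for amalgamated free product
$\Cs$-algebras}, Int. Math. Res. Not. (2016).

\bibitem{Hi} N.~Higson, \emph{Categories of fractions and excision in
$KK$-theory}, J. Pure Appl. Algebra \textbf{65} (1990).

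\bibitem{Ka} M.~Karoubi, \emph{$K$-theory. An introduction}, Grundlehren Math.
Wiss. 226, Springer, 1978.

\bibitem{MT} A.~Megretski and S.~Treil, \emph{Power distribution inequalities
in optimization and robustness of uncertain systems}, J. Math. Systems Estim.
Control \textbf{3} (1993).

\bibitem{OS} A.~Ostrowski and H.~Schneider, \emph{Some theorems on the inertia
of general matrices}, J. Math. Anal. Appl. \textbf{4} (1962).

\bibitem{Pi} M.~Pimsner, \emph{$KK$-groups of crossed products by groups acting
on trees}, Invent. Math. \textbf{86} (1986).

\bibitem{Sk} G.~Skandalis, \emph{Une notion de nucl\'earit\'e en
$K$-th\'eorie (d'apr\`es J.~Cuntz)}, $K$-Theory \textbf{1} (1988).

\bibitem{Th} K.~Thomsen, \emph{On the $KK$-theory and $E$-theory of amalgamated
free products of $\Cs$-algebras}, J. Funct. Anal. \textbf{201} (2003).

\bibitem{Wa} F.~Waldhausen, \emph{Algebraic $K$-theory of generalized free
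products}, Ann. of Math. \textbf{108} (1978).

\end{thebibliography}

\end{document}
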